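\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}

\begin{document}
\title{Bubbles, sectors and the site frequency spectrum in planar first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grow a population from one individual by first passage percolation on $\Z^2$ until it has $N$ members. Fusco, Gralka, Kayser, Anderson and Hallatschek predicted that its site frequency spectrum decays like $k^{-7/5}$ at low frequencies and like $k^{-5}$ at high frequencies. Ganguly, Schweinsberg and Shuai proved the first law for a patch of the directed landscape, the conjectured scaling limit, and left the second open. We prove both laws, and locate the transition between them, in the undirected lattice model itself. Our one unproved hypothesis is the standard one that the limit shape has positive continuous curvature. Under it, for a class of weights that includes the exponential law, the number of individuals with at least $m$ descendants is
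\[
N^{o(1)}\min\{Nm^{-2/5},(N/m)^4\}
\]
simultaneously for all $1\le m\le N$. The proof uses no exact solvability and no scaling limit. It rests on couplings that cut the population between two competing families and slide one family relative to the other.
\end{abstract}

\section{Introduction}

In a colony that grows in the plane, only the individuals near the edge have room to reproduce. A neutral mutation that occurs there may be carried along with the front and inherited by a large part of the colony. Common mutations are therefore far more numerous than in a well-mixed population. Our goal is to count them in the basic stochastic model of such a colony.

\subsection{The site frequency spectrum of a growing cluster}

Give the nearest-neighbor edges $e$ of $\Z^2$ independent weights $\omega_e$. Throughout, we assume that the weights have a finite exponential moment and a density $e^{-V}$ on $[0,\infty)$ with $V$ Lipschitz. The main example is the exponential law, which gives Richardson's version of the Eden growth model and is the model used to motivate \cite{gss}.

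Let $T(x,y)$ be the least total weight of a path from $x$ to $y$. The minimizing path, or geodesic, is almost surely unique. The individual at $x$ is born at time $T(0,x)$, and its ancestors are the sites of the geodesic from $0$ to $x$, including $x$. Let $\mathcal P_N$ consist of the first $N$ individuals born, let $D_N(z)$ be the number of descendants of $z$ in $\mathcal P_N$, and put
\[
L_N(m)=\#\{z:D_N(z)\ge m\}.
\]
If every birth brings a Poisson number of new mutations with mean $\theta$, then the number of mutations carried by at least $m$ individuals is conditionally Poisson with mean $\theta L_N(m)$. So $L_N$ is the cumulative site frequency spectrum.

The time constant $\mu(x)=\lim_{j\to\infty}j^{-1}\E T(0,jx)$ extends to a norm on $\R^2$, whose unit ball is the limit shape. We assume:
\begin{itemize}
\item[\textbf{(C)}] The norm $\mu$ is $C^2$ away from the origin, and the boundary of the limit shape has positive curvature everywhere.
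\end{itemize}
Hypotheses of this kind have been standard since Newman \cite{new}; see \cite{adh}. For exponential weights, strict convexity and differentiability have been announced in \cite{oai}. Spece \cite{spe} reports that an unrefereed draft, \emph{Fluctuations and curvature in planar first-passage percolation}, asserts (C) for a class of laws containing ours. We have not seen that draft and do not prove (C). We assume nothing about fluctuation exponents, concentration or coalescence beyond published unconditional results.

\subsection{Earlier work}

The two power laws were predicted in \cite{fgkah}, where they are attributed to \emph{bubbles}, clones that have lost contact with the front, and \emph{sectors}, clones that have not. Ganguly, Schweinsberg and Shuai \cite{gss} replaced the genealogy by the tree of infinite geodesics in the directed landscape and proved a law of large numbers with $k^{-7/5}$ decay. They expected this to describe first passage percolation at frequencies below $N^{-1/6}$, and posed the $k^{-5}$ law as an open problem. In the exactly solvable exponential last passage model, Bal\'azs, Basu and Bhattacharjee \cite{bbb} found the tail exponent $2/5$ for subtrees of the geodesic tree in a fixed direction. Alexander \cite{ale23} studied the density of geodesics in first passage percolation under further unproved hypotheses on the fluctuations.

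Our proof passes through the fluctuation exponent $1/3$. Armstrong and Bou-Rabee \cite{ab} report a power saving in the variance under a curvature condition. Two December 2026 drafts on Riemannian models, described in \cite{si}, announce fluctuations of order $n^{1/3}$, and the title of one of them refers to two sources. The lattice draft mentioned above also concerns fluctuations. We therefore claim no priority for the exponent $1/3$ or for the idea of comparing two sources, but we prove in full the estimates that we need. The couplings in Sections~\ref{sec:upper} and~\ref{sec:lower} can be viewed as inequalities that replace the exact covariance--coalescence identities of Gu, Quastel and Xian \cite{gqx} and Zhang \cite{zha} for the directed landscape. That separating two families speeds up growth is a classical fact for the one-dimensional contact process \cite[Chapter VI]{lig}.

\subsection{Main results}

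Define
\[
\Psi_N(m)=\min\{Nm^{-2/5},(N/m)^4\}.
\]
The first expression is the smaller one when $m\le N^{5/6}$.

\begin{theorem}\label{thm:pop}
Assume (C), and fix $\eps,A>0$. For large $N$, with probability at least $1-N^{-A}$,
\[
N^{-\eps}\Psi_N(m)\le L_N(m)\le N^{\eps}\Psi_N(m)\qquad\text{for all }1\le m\le N.
\]
In particular, almost surely and uniformly in $\beta\in[0,1]$,
\[
\frac{\log L_N(N^\beta)}{\log N}\longrightarrow\min\Big\{1-\frac{2\beta}5,\ 4-4\beta\Big\}.
\]
\end{theorem}

Now sample $n$ individuals uniformly from $\mathcal P_N$ without replacement. Let $L_{\ge k,n}$ be the number of sites that are ancestral to at least $k$ of them.

\begin{theorem}\label{thm:sample}
Assume (C), and fix $\eps,A>0$. For large $N$ and any $n\le N$, with probability at least $1-N^{-A}$, for all $N^\eps\le k\le n$ the quantity $L_{\ge k,n}$ is within a factor $N^\eps$ of
\[
\begin{cases}
N^{3/5}(k/n)^{-2/5}&\text{if }k/n\le N^{-1/6},\\
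(k/n)^{-4}&\text{if }k/n\ge N^{-1/6}.
\end{cases}
\]
\end{theorem}

\begin{remark}
{\em These are the cumulative forms of the laws $k^{-7/5}$ and $k^{-5}$, and the transition is at the frequency anticipated in \cite{gss}. Because of the factor $N^\eps$, the theorems identify exponents but not constants, and they do not give the formula of \cite{gss} for fixed $k$. We do not treat samples taken from the boundary.}
\end{remark}

\subsection{Understanding the exponents}

Consider an individual at distance $\rho$ from the origin whose clone extends a distance $\ell$. If $\ell\le\rho$, the clone has width $\ell^{2/3}$ and area $m=\ell^{5/3}$. A fraction $\ell^{-2/3}=m^{-2/5}$ of all individuals found a clone this long. Since $\ell$ is at most of order $N^{1/2}$, such clones have area at most about $N^{5/6}$.

Once $\ell$ exceeds $\rho$, the boundaries of the clone move apart linearly, and it fills a sector of angle $\rho^{-1/3}$. It then has $m=N\rho^{-1/3}$ members. There are $\rho^2\cdot\rho^{-2/3}=(N/m)^4$ founders of such clones.

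\subsection{Organization of the paper}

Section~\ref{sec:outline} states the four estimates behind the theorems, and Section~\ref{sec:prelim} collects general tools. Section~\ref{sec:sfs} derives the spectrum. Sections~\ref{sec:upper} and~\ref{sec:lower} contain the two couplings.

\section{An outline of the proofs}\label{sec:outline}

We assume (C) from now on. The constants $c,C$ may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$. We write $U\prec B$ if, for every $\eps>0$, we have $|U|\le N^\eps B$ w.o.p. For deterministic quantities, $U\succ B$ means $B\prec U$.

All lengths and coordinates that serve as parameters are bounded by an arbitrary fixed power of $N$, slopes lie in a fixed bounded interval, and estimates are uniform in these parameters. An estimate that holds w.o.p.\ for given sites therefore holds simultaneously for all sites of a box of polynomial size. We use this without comment. A length is \emph{large} if it is at least $N^\delta$ for some fixed $\delta>0$.

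Fix a slope $v$, and let $\lambda(x)=\lambda_v(x)=\nabla\mu(v,1)\cdot x$. The \emph{reduced weight} of a path from $x$ to $y$ is its weight minus $\lambda(y-x)$. For a site $x$ and a height $h\ge1$, let $\widehat X^h(x)$ be the least reduced weight of a path from $x$ to the horizontal line $h$ units above $x$. Let $X^h(x)$ be the same minimum over paths that stay in the closed strip between the two lines. We abbreviate $X_j=X^h_j=X^h((j,0))$, write $\gamma_j$ for the minimizing path, and set
\[
Z_r=Z_r^h=X_0^h-X_r^h .
\]
The sequence $(X_j)$ is stationary, so $\E Z_r=0$.

\begin{proposition}\label{prop:inc}
We have $Z_r^h\prec r^{1/2}$.
\end{proposition}

\begin{proposition}\label{prop:conc}
We have $T(x,y)-\mu(y-x)\prec|y-x|^{1/3}$.
\end{proposition}

\begin{proposition}\label{prop:low}
If $h$ is large and $\eps>0$, then $\P(X^h_0>N^{-\eps}h^{1/3})\ge N^{-\eps}$ for all sufficiently large $N$.
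\end{proposition}

To prove these, we grow two families from sources $r$ apart. Sliding one family toward the other costs time only when the two nearly tie in the race to the top of the strip. This gives Proposition~\ref{prop:inc}, and Proposition~\ref{prop:conc} follows by iteration. Sliding the families apart never costs time, and it saves time when they nearly tie and their geodesics merge. This gives Proposition~\ref{prop:low}.

Proposition~\ref{prop:conc} shows that clones are narrow. Proposition~\ref{prop:low} and the van den Berg--Kesten inequality show that few lineages can run side by side, which gives the last estimate.

\begin{proposition}\label{prop:count}
For $1\le\ell\le\rho$, the number of sites $z$ with $\rho\le|z|\le2\rho$ that have a descendant at distance at least $\ell$ from $z$ is $\prec\rho^2\ell^{-2/3}$.
\end{proposition}

\section{Results for first passage percolation}\label{sec:prelim}

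By (C), homogeneity and compactness, for nonzero $x,z\in\R^2$,
\begin{equation}\label{curv}
c|x|\,\angle(x,z)^2\le\mu(x)-\nabla\mu(z)\cdot x\le C|x|\,\angle(x,z)^2 .
\end{equation}
Write $G(x)=\mu(x)-\lambda(x)$ for the middle expression when $z=(v,1)$.

There is a constant $c_1>0$ such that, for every $\eps>0$, the following holds w.o.p.\ in any box of polynomial size:
\begin{equation}\label{typ}
\begin{gathered}
\text{every edge has weight at most $N^\eps$, and every self-avoiding path}\\
\text{from the box with $j\ge N^\eps$ edges has weight at least $c_1j$.}
\end{gathered}
\end{equation}
The second assertion is a union bound over paths, using $\E e^{-\beta\omega_e}\to0$ as $\beta\to\infty$.

We quote two results, both valid under our assumptions on the weights. For $|x|\ge2$ and $u\ge0$,
\begin{equation}\label{classical}
\P\big(|T(0,x)-\E T(0,x)|\ge u|x|^{1/2}\big)\le Ce^{-cu},\qquad
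0\le\E T(0,x)-\mu(x)\le C|x|^{1/2}\log|x| .
\end{equation}
The first follows from \cite{dhs}, and the second is from \cite{ale97}. Let $\mathsf H(\chi)$ be the statement that $T(x,y)-\mu(y-x)\prec|y-x|^\chi$. By \eqref{classical}, $\mathsf H(1/2)$ holds.

Since $G(y-x)\ge c|y-x|$ when $y-x$ has height $h$ and length at least $Ch$, \eqref{classical} also shows that the minima defining $X^h$ and $\widehat X^h$ are attained, and that
\begin{equation}\label{tail}
\P(|X^h(x)|+|\widehat X^h(x)|>u)\le Ce^{-c\sqrt u}\qquad\text{for }u\ge Ch .
\end{equation}
So when we take moments of these variables, discarding the complement of an overwhelmingly likely event costs $O(N^{-A})$ for every $A$.

A \emph{chord} of a path is a vector $y-x$, where the path visits $x$ before $y$. The next lemma is a deterministic form of Newman's straightness argument \cite{new}.

\begin{lemma}\label{lem:straight}
Let $\chi<1$ and $B\ge1$. Let $x_0,\dots,x_J$ be a self-avoiding path, and suppose there are numbers $t_i$ with $|t_j-t_i-\mu(x_j-x_i)|\le B|x_j-x_i|^\chi$ for all $i<j$. Then every chord of length $\ell$ makes an angle at most $C(B\ell^{\chi-1})^{1/2}$ with $x_J-x_0$.
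\end{lemma}

\begin{proof}
Let $\ell=|x_j-x_i|$. We may assume that $B\ell^{\chi-1}$ is below a small constant. Let $j'$ be the first index after $j$ with $|x_{j'}-x_j|\ge\ell$, or $j'=J$ if there is none. Then
\[
\mu(x_j-x_i)+\mu(x_{j'}-x_j)-\mu(x_{j'}-x_i)\le CB\ell^\chi .
\]
By \eqref{curv} with $z=x_{j'}-x_i$, the left side is at least $c\ell\,\angle(x_j-x_i,z)^2$. So replacing $j$ by $j'$ turns the chord by at most $C(B\ell^{\chi-1})^{1/2}$. It multiplies the $\mu$-length of the chord by at least $1+c$ if $j'<J$, and by at least $1/2$ in any case. Repeat until $j=J$, and then do the same at the other end. The angles are bounded by a geometric series.
\end{proof}

\begin{lemma}\label{lem:strip}
We have $X^h(x)-\widehat X^h(x)\prec1$ and $\E X^h_0\ge0$. If $\mathsf H(\chi)$ holds for some $\chi\le1/2$, then $X^h_0\prec h^\chi$, and every chord $u$ of $\gamma_0$ satisfies
\[
|u|\prec h,\qquad \angle(u,(v,1))\prec|u|^{-(1-\chi)/2}.
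\]
Moreover, the part of $\gamma_0$ spanned by $u$ has reduced weight $\prec|u|^\chi$.
\end{lemma}

\begin{proof}
Under $\mathsf H(\chi)$, the reduced weight of a geodesic with displacement $u$ differs from $G(u)$ by $\prec|u|^\chi$. As $G\ge0$, with $G(u)\le C$ for the site $u$ nearest to $h(v,1)$, we get $\widehat X^h\prec h^\chi$. The displacement $u$ of the minimizing path thus has $G(u)\prec|u|^\chi$. By \eqref{curv}, it satisfies the two displayed bounds. By \eqref{typ} and Lemma~\ref{lem:straight}, with $t_i$ the accumulated weight, so does every chord of that path. The bound on the reduced weights follows from \eqref{curv}.

Taking $\chi=1/2$, we see that all horizontal chords of this path have length $\prec1$. Keep its part from the last visit to the lower line to the next visit to the upper line, and join the start to it by a horizontal segment. By \eqref{typ}, this shows $X^h-\widehat X^h\prec1$. The weight of each subpath of $\gamma_0$ therefore exceeds the passage time between its endpoints by $\prec1$, and the first paragraph applies to $\gamma_0$ as well.

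For the mean, cross $J$ consecutive strips, each time taking the best path from the current endpoint. The $J$ reduced weights each have the law of $X^h_0$, since the path in one strip ends when it first reaches the top or else uses edges of the top line. To make this exact, we agree once and for all that a strip contains the edges of its lower boundary line but not those of its upper one. This changes passage times in the strip by $\prec1$, by \eqref{typ}, and makes consecutive strips independent. Hence $J\,\E X^h_0\ge\E\widehat X^{Jh}(0)$. By \eqref{classical}, the right side is $o(J)$ as $J\to\infty$.
\end{proof}

The next lemma adapts an argument of Basu, Hoffman and Sly \cite{bhs}; see also \cite{ale23}. We use the van den Berg--Kesten inequality for general product measures \cite{agh}: if an event defined by the existence of a path of small weight has probability $q$, then $M$ edge-disjoint such paths exist with probability at most $q^M$.

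\begin{lemma}\label{lem:few}
Assume Proposition~\ref{prop:inc}. Suppose $t$ is large and $\P(X^h_0>2t)\ge p\ge N^{-C}$. Consider families of edge-disjoint paths that start at height $0$, end on first reaching height $Jh$, stay within distance $W$ of the line $\R(v,1)$, and have reduced weight at most $Jt$. The largest size of such a family is $\prec J(1+W/t^2)/p$.
\end{lemma}

\begin{proof}
Cut each path where it first reaches the heights $h,2h,\dots$. One of the $J$ pieces has reduced weight at most $t$. Fix a small $\eps>0$, and cover the possible starting points of pieces by $CN^\eps J(1+W/t^2)$ horizontal segments of length $N^{-\eps}t^2$.

Let $I$ be one segment and $x_0\in I$. By Proposition~\ref{prop:inc} and Lemma~\ref{lem:strip}, w.o.p.\ $\widehat X^h(x)\ge X^h(x_0)-t$ for all $x\in I$. So a path of reduced weight at most $t$ from $I$ to the line $h$ units higher exists with probability at most $1-p/2$. Hence w.o.p.\ there are fewer than $N^\eps/p$ edge-disjoint such paths. Sum over $I$.
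\end{proof}

Both couplings use the following standard fact, which we call \emph{adaptive sampling}. Inspect the entries of an i.i.d.\ array one at a time, each at most once. Before seeing an entry, decide from the earlier observations whether to copy it to a vacant position of a second array, and to which one. Fill the positions that remain vacant with independent values. Then the second array is i.i.d.\ with the same law, because each copied value has that law given everything before it.

\section{Sampling from the entire population}\label{sec:sfs}

In this section we assume Propositions~\ref{prop:inc}--\ref{prop:low}. By Proposition~\ref{prop:conc} and Lemma~\ref{lem:straight}, every chord $u$ of the geodesic from $0$ to $x$ satisfies
\begin{equation}\label{chord}
\angle(u,x)\prec|u|^{-1/3}.
\end{equation}
If $x$ is a descendant of $z\ne0$, then $z$ and $x-z$ are both chords, so $\angle(x-z,z)\prec|x-z|^{-1/3}+|z|^{-1/3}$. Therefore, for $\ell\ge1$,
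\begin{equation}\label{size}
\#\{\text{descendants of $z$ within distance $\ell$ of $z$}\}\prec\ell^{5/3}+\ell^2|z|^{-1/3}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Fix a small $\delta>0$ and put $\eps=\delta/10$. We allow a loss of $N^{C\delta}$, so we may assume $\ell\ge N^{2\delta}$. By symmetry it is enough to count sites with $|z_1|\le z_2$. Cover them by $C\rho^2\ell^{-2/3}$ horizontal segments of length $\ell^{2/3}$. We show that each segment $I$ contains at most $N^{C\delta}$ sites with a descendant at distance $\ell$.

Choose $|v|\le1$ so that $\angle(z,(v,1))\le C\ell^{-1/3}$ for all $z\in I$. This is possible because $\ell\le\rho$. Let $z\in I$ be one of the sites to be counted, and follow a line of descent from $z$ until it is at distance $\ell$. By \eqref{chord}, each chord $u$ of the resulting geodesic from $0$ with $|u|\le3\ell$ satisfies $\angle(u,(v,1))\prec|u|^{-1/3}$. The line of descent therefore rises by at least $\ell/3$.

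Put $J=\lceil N^\delta\rceil$ and $h=\lfloor\ell/(3J)\rfloor$, and stop the line of descent when it has risen by $Jh$. W.o.p.\ it stays within $W=N^\eps\ell^{2/3}$ of the line through the center of $I$ in direction $(v,1)$. By \eqref{curv} and Proposition~\ref{prop:conc}, its reduced weight is at most $N^\eps\ell^{1/3}$.

The angle bound also shows that if one counted site of $I$ is an ancestor of another, their distance is $\prec1$. Sites at distance at least $N^\eps$ thus have disjoint lines of descent. Apply Lemma~\ref{lem:few} with $t=\frac12N^{-\eps}h^{1/3}$ and $p=N^{-\eps}$, as Proposition~\ref{prop:low} permits. We have $Jt\ge N^\eps\ell^{1/3}$ and $J(1+W/t^2)/p\le N^{C\delta}$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pop}]
Let $R=N^{1/2}$. By $\mathsf H(1/2)$ and \eqref{typ}, w.o.p.\ $\mathcal P_N$ lies in the disc of radius $CR$. Fix a small $\eps>0$. We prove both bounds with a loss of $N^{C\eps}$.

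\emph{Upper bound.} We may take $m>1$ and ignore the origin. Sort the sites $z$ with $D_N(z)\ge m$ into $O(\log^2N)$ dyadic classes, in which $\rho\le|z|<2\rho$ and the farthest descendant of $z$ in $\mathcal P_N$ is at distance between $\ell$ and $2\ell$. Here $\rho,\ell\le CR$.

If $\ell\le\rho$ and the class is nonempty, \eqref{size} gives $m\prec\ell^{5/3}$. By Proposition~\ref{prop:count}, the class has $\prec N\ell^{-2/3}\prec Nm^{-2/5}$ members. Also $m\prec N^{5/6}$, so $Nm^{-2/5}\prec\Psi_N(m)$.

If $\ell>\rho$, then \eqref{size} gives $m\prec N\rho^{-1/3}$. By Proposition~\ref{prop:count} with $\rho$ in place of $\ell$, the number of members is
\[
\prec\rho^{4/3}\prec\min\{N^{2/3},(N/m)^4\}\le\Psi_N(m).
\]

\emph{Lower bound.} There is a constant $c_2>0$ such that at least $N/2$ individuals $x\in\mathcal P_N$ have $|x|\ge8c_2R$. Let $1\le\ell\le c_2R$, and count pairs $(x,z)$, where $x$ is such an individual and $z$ is an ancestor of $x$ with $\ell\le|x-z|\le2\ell$. There are at least $N\ell/4$ pairs. Each $z$ occurs in $\prec\ell^{5/3}$ of them, by \eqref{size}, and the number of distinct $z$ is $\prec N\ell^{-2/3}$, by Proposition~\ref{prop:count}. Sites that occur in fewer than $N^{-\eps}\ell^{5/3}$ pairs thus account for at most half of the pairs. Hence w.o.p.
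\begin{equation}\label{low1}
L_N(N^{-\eps}\ell^{5/3})\ge N^{1-\eps}\ell^{-2/3}.
\end{equation}

Next let $1\le\rho\le c_2R$, and use instead the ancestors with $\rho\le|z|\le2\rho$. There are at least $N\rho/4$ pairs, each $z$ occurs in $\prec N\rho^{-1/3}$ of them, and the number of distinct $z$ is $\prec\rho^{4/3}$. In the same way,
\begin{equation}\label{low2}
L_N(N^{1-\eps}\rho^{-1/3})\ge N^{-\eps}\rho^{4/3}.
\end{equation}

Given $m$, use \eqref{low1} with $\ell=(N^\eps m)^{3/5}$ if this is at most $c_2R$. Otherwise $\Psi_N(m)\le CN^{2/3+\eps}$, and for $m\le N^{1-\eps}$ we use \eqref{low2} with $\rho=\min\{c_2R,(N^{1-\eps}/m)^3\}$. For $m>N^{1-\eps}$ we have $\Psi_N(m)\le N^{4\eps}$, and the origin shows that $L_N(m)\ge1$.

The almost sure statement follows from the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Given the weights, the number of sampled descendants of $z$ is hypergeometric with mean $nD_N(z)/N$. By Chernoff's bound, w.o.p.\ for all $z$ and all $k\ge N^\eps$, this number is at least $k$ if its mean is at least $2k$, and less than $k$ if its mean is at most $k/2$. So
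\[
L_N(2kN/n)\le L_{\ge k,n}\le L_N(kN/(2n)).
\]
Apply Theorem~\ref{thm:pop}. When $k>n/2$, use $L_{\ge k,n}\ge1$ for the lower bound.
\end{proof}

\section{Sliding two families together}\label{sec:upper}

Fix $v$ and a strip $S$ of height $h$ above the horizontal axis, and let $T^S$ denote passage times inside $S$. For $r\ge1$ and $s\in\R$, place sources at $a=(0,0)$ and $b=(r,0)$, and set
\[
\tau_a(x)=T^S(a,x),\qquad\tau_b(x)=s+\lambda(b)+T^S(b,x),\qquad\tau=\min\{\tau_a,\tau_b\}.
\]
Almost surely there are no ties. The sites with $\tau=\tau_a$ form the \emph{tree of $a$}, and the others form the \emph{tree of $b$}. One tree may be empty. Each site other than a root has a parent, the previous site on its geodesic.

We \emph{explore} $S$ by visiting its sites in increasing order of $\tau$. When a site is visited, we inspect those of its edges that have not yet been inspected. The next site, its parent and its value of $\tau$ are determined by the weights inspected so far. Put
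\[
Y_r(s)=\min\{X_0,X_r+s\}=\min_{y\in\Z\times\{h\}}\big(\tau(y)-\lambda(y)\big),
\]
and call the path that attains this minimum the \emph{winning path}. It is $\gamma_0$ or $\gamma_r$, and it lies in one of the trees.

Since $Y_r(s)=X_0-(Z_r-s)^+$ and $\E Z_r=0$, every polynomial $\phi$ satisfies
\begin{equation}\label{layer}
\E\phi(Z_{r'})-\E\phi(Z_r)=\int_\R\phi''(s)\big(\E Y_r(s)-\E Y_{r'}(s)\big)\,ds .
\end{equation}
By \eqref{tail}, values of $|s|$ beyond a suitable power of $N$ contribute $O(N^{-A})$. So we only consider polynomially bounded $s$.

\begin{lemma}\label{lem:together}
For every $\eps,A>0$, with $K=N^\eps$,
\[
\E Y_{r-1}(s)\le\E Y_r(s)+K\,\P(|Z_r-s|\le K)+O(N^{-A}).
\]
\end{lemma}

\begin{proof}
Suppose that $a$ starts first, that is, $s+\lambda(b)\ge0$. Otherwise exchange the roles of the sources. Let $K_0=N^{\eps/4}$ and $e_1=(1,0)$.

We build an environment $\omega'$ during the exploration. Call a site $x$ of the tree of $b$ \emph{blocked} if some site of the tree of $a$ within distance $K_0^2$ of $x$ was visited before $x$. When an edge $e$ is inspected from a site of the tree of $a$, copy its weight to position $e$, if that position is vacant. When it is inspected from an unblocked site of the tree of $b$, copy its weight to position $e-e_1$. That position is always vacant, since otherwise the site would be blocked. By adaptive sampling, $\omega'$ has the law of $\omega$. We work on the event that \eqref{typ}, with $K_0$ in place of $N^\eps$, holds for both environments.

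We claim that every edge inspected from a site $x'$ of the tree of $a$, in our polynomial box, is copied. Otherwise its position was filled from an unblocked site $x$ with $|x-x'|_1\le2$ and $\tau(x)<\tau(x')\le\tau(x)+2K_0$. Let $x''$ be the last site of the geodesic from $a$ to $x'$ that was visited before $x$. It exists because $a$ is visited first. The geodesic from $x''$ to $x'$ has weight at most $3K_0$, so it has at most $CK_0$ edges. Then $x$ was blocked, a contradiction.

Let $Y'$ be $Y_{r-1}(s)$ evaluated in $\omega'$. If the winning path starts at $a$, it is copied in place. If it starts at $b$ and has no blocked site, it is copied with a shift by $-e_1$. In both cases $Y'\le Y_r(s)$.

In the remaining case, let $x$ be the last blocked site of the winning path, and let $x'$ be a site that blocks it. In $\omega'$, follow the geodesic from $a$ to $x'$, take at most $CK_0^2$ steps to the shifted winning path just after $x$, and follow that path to its end. Since $\tau(x')<\tau(x)$, this gives $Y'\le Y_r(s)+CK_0^3$. The same detour in $\omega$, with no shift, gives $X_r+s\le X_0\le X_r+s+CK_0^3$. So w.o.p.\ $Y'\le Y_r(s)+K\mathbf 1\{|Z_r-s|\le K\}$. Take expectations.
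\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inc}]
Take $\phi(z)=z^{2p}$ in \eqref{layer}. By Lemma~\ref{lem:together},
\[
\E Z_r^{2p}-\E Z_{r-1}^{2p}\le C_pK^2\,\E(|Z_r|+K)^{2p-2}+1 .
\]
Since $Z_0=0$, induction on $p$ gives $\E Z_r^{2p}\le C_p(K^2r)^p$. Now use Markov's inequality with $p$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We show that $\mathsf H(\chi)$ implies $\mathsf H(\chi')$, where $1/3<\chi\le1/2$ and $\chi'=(1+\chi)/4$. The iterates of $1/2$ converge to $1/3$, and lengths are polynomially bounded, so this gives $\mathsf H(1/3)$.

\emph{Concentration.} Let $w=N^\eps h^{(1+\chi)/2}$. Define $\widetilde X_j$ like $X_j$, but allow only paths within horizontal distance $w$ of the line $(j,0)+\R(v,1)$. By Lemma~\ref{lem:strip}, $\widetilde X_j=X_j$ w.o.p. For $r=\lceil3w\rceil$, the variables $\widetilde X_0$ and $\widetilde X_r$ are independent and have the same law. If $M$ is their median, then
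\[
\P(|\widetilde X_0-M|>u)\le2\P(|\widetilde X_0-\widetilde X_r|>u).
\]
By Proposition~\ref{prop:inc} and Lemma~\ref{lem:strip}, w.o.p.\ both $X^h(x)$ and $\widehat X^h(x)$ are within $N^\eps h^{\chi'}$ of $M$.

\emph{Centering.} Crossing $h$ consecutive strips greedily shows that $\widehat X^{h^2}(0)\le h(M+N^\eps h^{\chi'})$. Cutting its minimizing path where it first reaches the heights $h,2h,\dots$ shows that $\widehat X^{h^2}(0)\ge h(M-N^\eps h^{\chi'})$. But $\widehat X^{h^2}(0)\prec h$ by Lemma~\ref{lem:strip}. Hence $X^h(x)\prec h^{\chi'}$ and $\widehat X^h(x)\prec h^{\chi'}$.

\emph{Two fixed endpoints.} By lattice symmetry, take $y-x=h(v,1)$ with $|v|\le1$. Then $T(x,y)-\mu(y-x)\ge\widehat X^h(x)$, which is the lower bound in $\mathsf H(\chi')$.

For the upper bound, let $x^0=x$. Given $x^i$, write $y-x^i=h_i(v_i,1)$, and let $x^{i+1}$ be the endpoint of the minimizing path for $X^{\lfloor h_i/2\rfloor}(x^i)$ with slope $v_i$. This path has reduced weight $\prec h_i^{\chi'}$. By the lower bound just proved and \eqref{curv}, $x^{i+1}$ is at distance $\prec h_i^{(1+\chi')/2}$ from the midpoint of $x^i$ and $y$. Using \eqref{curv} once more,
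\[
T(x^i,x^{i+1})+\mu(y-x^{i+1})-\mu(y-x^i)\prec h_i^{\chi'},\qquad v_{i+1}-v_i\prec h_i^{-(1-\chi')/2}.
\]
Stop when $h_i\le N^\delta$. Until then w.o.p.\ $|v_i|\le2$, and only polynomially many slopes can occur. Sum over $i$, and bound the last stretch by \eqref{typ}. As $\delta$ is arbitrary, $\mathsf H(\chi')$ follows.
\end{proof}

\section{Sliding two families apart}\label{sec:lower}

It remains to prove Proposition~\ref{prop:low}. We first work in a very tall strip, where a crude bound shows that nearby geodesics merge. We prove there that $\E Z_r^2$ grows linearly, and then transfer this to height $h$. Lemma~\ref{lem:strip} is now available with $\chi=1/3$.

In Sections~\ref{sub:merge}--\ref{sub:gain}, $r_0$ is a large integer, $S$ is the strip of height $H=r_0^{50}$, and $X_j,\gamma_j,Z_r,Y_r$ refer to $S$.

\subsection{Geodesics merge in a tall strip}\label{sub:merge}

\begin{lemma}\label{lem:merge}
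Uniformly in $1\le r\le r_0$, with probability $1-o(1)$ the paths $\gamma_0$ and $\gamma_r$ meet before reaching height $H/2$.
\end{lemma}

\begin{proof}
Let $h=r_0^{24}$, and fix $\eps$ sufficiently small. We start with a weak fluctuation bound, in the manner of \cite{np,cha}. Let $\widetilde X$ be $X^h_0$ restricted to the tube of width $w=N^\eps h^{2/3}$ around $\R(v,1)$, so that $\widetilde X=X^h_0$ w.o.p. Multiply the $O(hw)$ weights in the tube by $1+\kappa$, where $\kappa=c(hw)^{-1/2}$. The log-density of one weight at $u$ changes by $O(\kappa(1+u))$, so the squared Hellinger distance is $O(\kappa^2)$ per edge. For small $c$, the joint law thus moves by at most $1/4$ in total variation. By \eqref{typ}, $\widetilde X$ increases by at least $c_1\kappa h$ w.o.p. Therefore
\[
\P(|\widetilde X|\ge c_1\kappa h/2)\ge1/3,
\]
and $\E|X^h_0|\succ h^{1/6}$.

As $\E X_0^h\ge0$, the positive part of $X^h_0$ also has mean $\succ h^{1/6}$. Since $X^h_0\prec h^{1/3}$, integrating the tail shows that there is a $t$ with
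\[
N^{-\eps}h^{1/6}\le t\le N^\eps h^{1/3},\qquad p:=\P(X^h_0>2t)\ge N^{-\eps}h^{1/6}/t .
\]
Put $J=\lceil N^{2\eps}h^{1/2}t^{-3/2}\rceil$ and $W=N^\eps(Jh)^{2/3}$. Then $Jt\ge N^\eps(Jh)^{1/3}$ and $Jh<H/2$.

Stop the paths $\gamma_j$, $0\le j\le W$, when they first reach height $Jh$. Two of them that meet coincide from then on, so those with distinct endpoints are disjoint. By Lemma~\ref{lem:strip}, Lemma~\ref{lem:few} applies with $2W$ in place of $W$. So w.o.p.\ the number of distinct endpoints is at most
\[
N^{C\eps}\,\frac{JW}{pt^2}\le N^{C\eps}\,Wh^{1/3}t^{-5/2}\le N^{C\eps}\,Wh^{-1/12}.
\]
By planarity the endpoints are monotone in $j$. Consider $j=0,r,2r,\dots$ and use stationarity. The endpoints of $\gamma_0$ and $\gamma_r$ differ with probability at most $N^{C\eps}rh^{-1/12}\le N^{C\eps}/r_0$, which tends to zero.
\end{proof}

\subsection{Near ties at a heavy site}

Fix a small $\eps>0$, and set $K=\lceil N^\eps\rceil$ and $\eta=1/K$. Let $K\le r\le r_0$, and use the notation of Section~\ref{sec:upper}. Let $\mathcal G_s$ be the event that the winning path starts at $a$ and contains a site $z\ne a$, below the top line, such that
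\begin{enumerate}
\item every edge at $z$ has weight at least $3\eta$;
\item some neighbor $q$ of $z$ lies in the tree of $b$ and satisfies $\tau(q)+\omega_{qz}\le\tau(z)+\eta/2$.
\end{enumerate}
These conditions imply $\tau(q)<\tau(z)$.

\begin{lemma}\label{lem:surgery}
We have $\int\P(\mathcal G_s)\,ds\ge cK^{-2}$, even if the integral is restricted to $|s|\le r_0$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $\gamma_0$ and $\gamma_r$ meet before height $H/2$, that $a\notin\gamma_r$, that any $K$ consecutive edges of $\gamma_r$ include one of weight at least $c_1$, and that
\[
|Z_r|+1<\min\{r_0,\ T(a,b)-\lambda(b)\}.
\]
We have $\P(\mathcal E)=1-o(1)$, by Lemmas~\ref{lem:merge} and~\ref{lem:strip}, \eqref{typ}, Proposition~\ref{prop:inc}, and the bound $G(b)\ge cr$. Let
\[
\mathcal E_s=\mathcal E\cap\{0<X_r+s-X_0<\eta/2\}.
\]
Then $\int\P(\mathcal E_s)\,ds\ge\eta/4$, so it suffices to prove $\P(\mathcal G_s)\ge c\P(\mathcal E_s)/K$.

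\emph{The modification.} On $\mathcal E_s$, write $\gamma_r=(u_0,u_1,\dots)$. Let $z=u_i$ be the first of its sites that can be reached from $a$ by a path $P$ in $S$ that meets $\gamma_r$ only at $z$ and has weight less than $\tau_b(z)$. The site where $\gamma_0$ joins $\gamma_r$ has this property, so $z$ comes before height $H/2$. The last condition in $\mathcal E$ gives $i\ge1$. Let $q=u_{i-1}$.

Let $j$ be the first index greater than $i$ such that $u_ju_{j+1}$ has weight at least $c_1$, and call this the \emph{heavy edge}. Then $j\le i+K$. Put $\Sigma=\{u_i,\dots,u_j\}$, and change the weights as follows:
\begin{itemize}
\item add $3\eta$ to every edge at $z$;
\item add $9\eta$ to every other edge that has an endpoint in $\Sigma$ and is not in $\gamma_r$;
\item subtract $8\eta$ from the heavy edge.
\end{itemize}
Primes will denote the modified quantities.

Consider a self-avoiding path with both endpoints outside $\Sigma$. If it uses the heavy edge, follow it from $u_j$ away from $u_{j+1}$. It either uses an edge raised by $9\eta$ or uses two edges at $z$. So the weight of any such path drops by at most $2\eta$, and it drops only if the path visits $z$. If the path meets $\Sigma$ and avoids the heavy edge, its weight rises by at least $3\eta$.

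\emph{The result lies in $\mathcal G_s$.} The weight of $\gamma_r$ drops by exactly $2\eta$, so $\gamma_r$ remains optimal from $b$. The weight of $P$ followed by the rest of $\gamma_r$ also drops by $2\eta$. Hence
\[
X_0-2\eta\le X_0'<X_r'+s<X_0-3\eta/2 .
\]
So $a$ still wins, by less than $\eta/2$, and its optimal path visits $z$. The optimal paths from both sources visit $z$, so $0<\tau_b'(z)-\tau_a'(z)<\eta/2$. As $\tau_b'(z)=\tau_b'(q)+\omega'_{qz}$, it remains to check that $q$ is in the modified tree of $b$. Since $\tau_b'(q)\le\tau_b(q)$ and ties have probability zero, it is enough that every self-avoiding path $Q$ from $a$ to $q$ has modified weight at least $\tau_b(q)$.

If $Q$ avoids $u_i,u_{i+1},\dots$, its weight is unchanged. By the minimality of $i$, it reaches its first site $u_l$ on $\gamma_r$ with weight at least $\tau_b(u_l)$. Its total weight is then at least $\tau_b(q)$.

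Suppose instead that $Q$ visits some $u_l$ with $l\ge i$. On $\mathcal E_s$ we have $\tau_a(u_l)\ge\tau_b(u_l)-\eta/2$, so the original weight of $Q$ is at least $\tau_b(q)+T^S(q,u_l)-\eta/2$. If we can take $l>j$, then $T^S(q,u_l)\ge c_1$, which exceeds $\eta/2+2\eta$. If not, $Q$ meets $\Sigma$ and avoids the heavy edge, so its weight rises by at least $3\eta$. This proves the claim.

\emph{The cost.} Partition $\mathcal E_s$ according to the value of $(\gamma_r,i,j)$. On each part, the modification is a translation by a vector of $\ell^1$ norm at most $CK\eta=C$. As $V$ is Lipschitz, it multiplies the density by at least $c$. The modified weights determine $\gamma_r$, and also $z$, which is the first site of $\gamma_r$ in the modified tree of $a$. There are at most $K$ choices for $j$. So the modification is at most $K$-to-one, and $\P(\mathcal G_s)\ge c\P(\mathcal E_s)/K$.
\end{proof}

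\subsection{The gain from separation}\label{sub:gain}

\begin{lemma}\label{lem:apart}
For $K\le r\le r_0$, polynomially bounded $s$, and every $A>0$,
\[
\E Y_{r+K}(s)\le\E Y_r(s)-c\eta^5\,\P(\mathcal G_s)+O(N^{-A}).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: colors.} Take two independent environments $\omega^0,\omega^1$ on $S$. We build $\omega$ from them during the exploration, and give each site a color in $\{0,1\}$. If $a$ is a root, it has color $0$, and if $b$ is a root, it has color $1$.

When a site $x$ is visited, let $i$ be the color of its parent, or its own color if it is a root. For each edge $e$ at $x$ that has no weight yet, inspect $\omega^i_e$, and set $\omega_e=\omega^i_e$ and $\widetilde\omega_e=\omega_e^{1-i}$. Suppose that $x$ is neither a root nor on the top line, and that it has a previously visited neighbor $q$ of color $1-i$ with
\[
\tau(q)+\omega_{qx}\le\tau(x)+\eta .
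\]
In that case we also inspect $\omega_e^{1-i}$ for these edges. If all of them satisfy $\widetilde\omega_e\le\omega_e-2\eta$, we call $x$ \emph{switched}, give it color $1-i$, and call one such $q$ its \emph{donor}. In all other cases $x$ has color $i$, and its donor is its parent.

Which copy of $e$ becomes $\omega_e$ is decided before either copy is seen. So $\omega$ and $\widetilde\omega$ are independent environments with the original law.

Following donors back from a site $x$ of color $i$ gives its \emph{color path}. This path starts at the root of color $i$, all its sites have color $i$, and $\tau$ increases along it. For each of its edges $yy'$, the value $\omega^i_{yy'}$ has been inspected, and
\begin{equation}\label{step}
\omega^i_{yy'}\le\tau(y')-\tau(y)+\eta\mathbf 1\{y'\text{ switched}\}-2\eta\mathbf 1\{y\text{ switched}\}.
\end{equation}
If the path to $x$ in its tree contains a switched site, so does its color path. Otherwise the two paths agree.

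\emph{Step 2: a fast path of one color.} Let $y^*$ be the endpoint of the winning path. We choose a path $\Gamma$ of a single color $i$ from a root $x_0$ to $y^*$, and define its \emph{saving} as $\tau(y^*)-\tau(x_0)$ minus its $\omega^i$-weight. The default choice is the color path of $y^*$. Neither $x_0$ nor $y^*$ is switched, so by \eqref{step} the saving is at least $\eta$ times the number of switched sites on this path.

On $\mathcal G_s$, let $z$ and $q$ be as in its definition, chosen as functions of $\omega$. Let $\mathcal G_s'$ be the event that, in addition, $\widetilde\omega_e\le\eta$ for all edges $e$ at $z$. By independence, $\P(\mathcal G'_s)\ge c\eta^4\P(\mathcal G_s)$. We claim that on $\mathcal G_s'$ we can save at least $\eta/2$.

This is clear if the winning path has a switched site. If it has none, all its sites have color $0$. Then $q$ has color $0$ too, since otherwise $z$ would have been switched. But $q$ is in the tree of $b$, so its color path contains a switched site. Let $\Gamma$ consist of the color path of $q$, the edge $qz$, and the winning path after $z$. The edge $qz$ satisfies \eqref{step} with an extra $\eta/2$, so $\Gamma$ saves at least $\eta/2$.

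In every case, for $y$ before $y'$ on $\Gamma$,
\begin{equation}\label{sub}
\text{the $\omega^i$-weight of $\Gamma$ from $y$ to $y'$ is at most }\tau(y')-\tau(y)+2\eta .
\end{equation}

\emph{Step 3: $\Gamma$ is straight.} By Lemma~\ref{lem:strip}, $y^*-x_0$ has length at most $CH$ and makes an angle $o(1)$ with $(v,1)$. By \eqref{sub} and \eqref{typ}, $\Gamma$ has at most $CH$ edges. Let $y$ come before $y'$ on $\Gamma$, and put $\ell=|y'-y|$. Proposition~\ref{prop:conc} for $\omega^i$ and \eqref{sub} give
\[
\big(\mu(y'-y)-\tau(y')+\tau(y)\big)^+\prec\ell^{1/3}.
\]
In the other direction, $\tau(y')-\tau(y)\le T^S(y,y')$, and
\[
T^S(y,y')-\mu(y'-y)\prec\ell^{2/3}.
\]
Indeed, move both points vertically until they are at least $N^\delta\ell^{2/3}$ from the boundary of $S$, for any small $\delta>0$. By Proposition~\ref{prop:conc} and \eqref{curv}, the geodesic between the new points stays in $S$ w.o.p.

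So Lemma~\ref{lem:straight} applies to $\Gamma$ with $t=\tau$ and $\chi=2/3$. W.o.p.,
\begin{equation}\label{nochord}
\text{no chord of $\Gamma$ has height at most $2$ and horizontal length at least $K-2$.}
\end{equation}

\emph{Step 4: separating the colors.} Build an environment $\omega''$ by copying each value $\omega^i_e$, when it is inspected, to position $e+iKe_1$, if that position is vacant. By adaptive sampling, $\omega''$ has the original law. We claim that under \eqref{nochord}, all the weights of $\Gamma$ are copied.

Suppose that $\Gamma$ has color $1$ and that the position for one of its edges was already filled from $\omega^0$. A value $\omega^0_e$ is inspected only if an endpoint of $e$ has color $0$ or has a neighbor of color $0$. So some site $y$ of color $0$ is within $\ell^1$ distance $2$ of $x+Ke_1$, for some $x\in\Gamma$. The color path of $y$ joins $a$ to $y$ in $S$ and avoids $\Gamma$. By \eqref{nochord}, the horizontal ray from $y$ to the right avoids $\Gamma$. So does the horizontal ray from $a$ to the left, because $\Gamma$ starts at $b$ and $r\ge K$. These three pieces join the two ends of the strip without meeting $\Gamma$. This is impossible, since $\Gamma$ crosses the strip. The case of color $0$ is the mirror image.

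Thus $\omega''$ contains a copy of $\Gamma$ that starts at $a$ or at $b+Ke_1$. Let $Y''$ be $Y_{r+K}(s)$ evaluated in $\omega''$. Then w.o.p.
\[
Y''\le Y_r(s)-\frac\eta2\,\mathbf 1_{\mathcal G_s'} .
\]
Take expectations.
\end{proof}

Combine \eqref{layer} for $\phi(z)=z^2$ with Lemmas~\ref{lem:surgery} and~\ref{lem:apart}. This gives $\E Z_{r+K}^2\ge\E Z_r^2+cK^{-7}$ for $K\le r\le r_0$. Summing, and recalling that $\eps$ is arbitrary, we get $\E Z_{r_0}^2\succ r_0$. Together with Proposition~\ref{prop:inc}, this yields
\begin{equation}\label{tall}
\E|Z^H_{r_0}|\succ r_0^{1/2}\qquad\text{for large $r_0$ and }H=r_0^{50}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:low}}

We use the comparison of increments by crossing paths, as in \cite{cp}. Let $h$ be large, fix a small $\eps>0$, and put
\[
r=\lfloor N^{-\eps}h^{2/3}\rfloor,\qquad H=r^{50},\qquad\kappa=N^{\eps/4}h^{-1/3}.
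\]
Let $S$ now be the strip of height $h$, with $a=(0,0)$ and $b=(r,0)$. For a function $f$ on its top line, set
\[
\Delta(f)=\min_y\{T^S(b,y)+f(y)\}-\min_y\{T^S(a,y)+f(y)\}.
\]
Suppose a minimizer for $(a,f)$ lies to the right of a minimizer for $(b,f')$. The two paths then intersect, and exchanging their ends gives $\Delta(f)\le\Delta(f')$.

Consider $f_0=-\lambda_v$, $f_\pm=-\lambda_{v\pm\kappa}$, and
\[
f_*(y)=\min_{y'\in\Z\times\{H\}}\{T^{S'}(y,y')-\lambda_v(y')\},
\]
where $S'$ is the strip of height $H$. Splitting a path where it first reaches height $h$ shows that
\[
Z^H_r-Z^h_r=\Delta(f_0)-\Delta(f_*),
\]
and that the first sites of the optimal paths in $S'$ at height $h$ are minimizers for $f_*$. By Lemma~\ref{lem:strip}, from either source, $f_0$ and $f_*$ have minimizers at distance $\prec h^{2/3}$ from $h(v,1)$. Likewise, $f_\pm$ has minimizers at distance $\prec h^{2/3}$ from $h(v\pm\kappa,1)$. Since $\kappa h=N^{\eps/4}h^{2/3}$, w.o.p.\ both $\Delta(f_0)$ and $\Delta(f_*)$ lie between $\Delta(f_+)$ and $\Delta(f_-)$.

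By stationarity, $\E\Delta(f_\pm)=-\lambda_{v\pm\kappa}(b)$. Hence, by (C),
\[
\E|Z_r^H-Z_r^h|\le Cr\kappa\le CN^{-\eps/4}r^{1/2}.
\]
With \eqref{tall}, this gives $2\E|X^h_0|\ge\E|Z^h_r|\succ r^{1/2}$. As $\eps$ is arbitrary, $\E|X^h_0|\succ h^{1/3}$.

Finally, $\E X^h_0\ge0$, so the positive part of $X^h_0$ has mean $\succ h^{1/3}$. Since also $X_0^h\prec h^{1/3}$, we conclude that $\P(X^h_0>N^{-\eps}h^{1/3})\ge N^{-\eps}$ for every $\eps>0$ and all large $N$. \qed

\end{document}
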